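\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\Kb}{\overline K}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cris}{\mathrm{cris}}

\begin{document}

\begin{abstract}
Let $X$ be any smooth projective threefold with trivial canonical bundle over a $p$-adic field $K$. We prove that the span of the $p$-adic Abel--Jacobi classes of one-cycles on $X$ contains the whole image of the Bloch--Kato exponential. Consequently these classes span $H^1_g(K,H^3(X_{\Kb},\Q_p(2)))$ whenever $X$ has potentially good reduction, and also for all abelian threefolds and all Calabi--Yau complete intersections in projective space, whatever their reduction. This proves the local Bloch--Kato conjecture for one-cycles on these threefolds. The cycles are divisors on small $p$-adic deformations of determinantal surfaces.
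\end{abstract}

\title{$p$-adic Jacobi Inversion on Calabi--Yau and Abelian Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A basic question about algebraic cycles is how large the image of the Abel--Jacobi map is. For a complex threefold with $h^{3,0}\neq0$, the map to the intermediate Jacobian is never onto. Over a finite extension $K$ of $\Q_p$, the intermediate Jacobian is replaced by the Bloch--Kato subspaces
\[
H^1_e\subset H^1_f\subset H^1_g\subset H^1(K,H^3(X_{\Kb},\Q_p(2))),
\]
and the natural form of Jacobi inversion asks whether cycles span $H^1_g$ over $\Q_p$. This is a case of the local analogue of the conjecture of Bloch and Kato on the image of $p$-adic regulators \cite{BK}.

That analogue was once expected for all smooth projective varieties and all higher Chow groups. Asakura and Saito disproved it for $K_1$ of generic surfaces of degree at least five \cite{AS}. It remains a conjecture for varieties defined over number fields (see \cite[Conjecture 1.0.1]{A2}). Positive results include Asakura's theorem on $K_2$ of Tate curves over certain fields \cite{A1} and the example of Asakura and Sato for $K_1$ of a surface with $p_g\neq0$ \cite{ASa}. For ordinary cycles, Kummer theory settles divisors and zero-cycles. In intermediate codimension there are formulas for the Abel--Jacobi values of special cycles on modular varieties, such as \cite{BDP}. We know of no surjectivity theorem for a general class of threefolds with $h^{3,0}\ne0$, even for quintics with good reduction.

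In this paper we treat all threefolds with trivial canonical bundle. Write $R(X)$ for the $\Q_p$-span of the Abel--Jacobi classes of homologically trivial one-cycles defined over $K$. Theorem \ref{main} states that
\[
H^1_e\subset R(X)\subset H^1_g,
\]
where the first inclusion is the new one. There is no condition on $p$, on $K$ or on the reduction of $X$, and $X$ need not come from a number field. The three spaces coincide when $X$ has potentially good reduction, is abelian, or is a complete intersection in projective space (Corollary \ref{equal}). For example, $\dim R(X)=102\,[K:\Q_p]$ for every smooth quintic threefold.

Following Voisin \cite{V1}, we look for cycles among the divisors on ample surfaces in $X$. The Noether--Lefschetz loci are critical loci of potential functions, as in Clemens \cite{Cl}. Over $\C$ one finds critical points by approximating a real cohomology class by rational ones. Over $K$ the Betti lattice is not available, and the critical points must moreover be $K$-rational. We therefore work near a family of determinantal surfaces of degree $m$. It has only $O(m^2)$ parameters, while a symmetric member carries on the order of $m^3$ exceptional curves. (Voisin used the nodes of symmetric determinantal surfaces for a different purpose in \cite{V2}.) The classes of these curves replace the lattice, and there are enough of them to prescribe both a $K$-rational critical point and the limit of the Abel--Jacobi values. The necessary transversality is proved over $\C$, by monodromy and the Ax--Schanuel theorem \cite{BT}. It is carried over to $K$ through formal power series, as in Lawrence--Venkatesh \cite{LV}.

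Section 2 recalls the conjecture, and Section 3 constructs the surfaces. Section 4 contains the complex part of the argument and Section 5 the $p$-adic part. We prove the main theorem in Section 6. In Section 7 we show that cycles over number fields suffice if $X$ is defined over a number field.

\section{The $p$-adic Abel--Jacobi Map and the Local Bloch--Kato Conjecture}

Let $K/\Q_p$ be finite, with absolute Galois group $G_K$. For a de Rham representation $V$, the exact sequence
\[
0\to\Q_p\to\mathbf B_{\cris}^{\varphi=1}\to\mathbf B_{\dR}/\mathbf B_{\dR}^+\to0
\]
gives a $\Q_p$-linear connecting map $\exp\colon D_{\dR}(V)/F^0\to H^1(K,V)$. Its image is $H^1_e(K,V)$. Under Tate duality the annihilator of $H^1_g(K,V)$ is $H^1_e(K,V^*(1))$. If $V\cong V^*(1)$, then
\begin{equation}\label{ge}
\dim H^1_g(K,V)-\dim H^1_e(K,V)=2\dim D_{\cris}(V)^{\varphi=1}.
\end{equation}
For these facts see \cite[\S3]{BK}.

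Let $X/K$ be a smooth projective geometrically connected threefold, and put $V_X=H^3(X_{\Kb},\Q_p(2))$. The cycle class in continuous \'etale cohomology induces
\[
AJ\colon CH^2(X)_{\hom}\otimes\Q\to H^1(K,V_X).
\]
The $\Q_p$-span $R(X)$ of its image lies in $H^1_g(K,V_X)$ by \cite{NN}.

\begin{conj}[Local Bloch--Kato conjecture for one-cycles]
If $X$ is defined over a number field, then $R(X)=H^1_g(K,V_X)$.
\end{conj}

Fix a very ample line bundle $\cO(1)$ with class $h$, and set
\[
V=V_X/hH^1(X_{\Kb},\Q_p(1)),\qquad J=D_{\dR}(V)/F^0.
\]
Let $\overline R$ be the image of $R(X)$ in $H^1(K,V)$.

\begin{lem}\label{reduce}
To prove $H^1_e(K,V_X)\subset R(X)$, it suffices to prove $\exp(J)\subset\overline R$ after replacing $K$ by a finite extension.
\end{lem}

\begin{proof}
Corestriction preserves Abel--Jacobi classes and is surjective on $H^1_e$, so we may extend $K$. By hard Lefschetz, $V_X\cong V\oplus H^5(X_{\Kb},\Q_p(3))$. The second component of $AJ(z)$ is the Kummer class of the Albanese image of $z\cdot h$, so it lies in $H^1_e$. The cycles $h\cdot P$ with $P\in\Pic^0(X)$ have first component zero and span $H^1_e$ of the second summand, by \cite[Example 3.11]{BK}.
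\end{proof}

\textbf{From now on $X$ has a nowhere vanishing $3$-form $\Omega$.}

\section{Construction of Families of Determinantal Surfaces}

Let $m$ be large, and let $B\subset|\cO(m)|$ be the locus of smooth surfaces. Consider maps
\[
M\colon\cE=\bigoplus_{i=1}^mP_i(-1)\longrightarrow\cF=\bigoplus_{j=1}^mP'_j,
\qquad P_i,P'_j\in\Pic^0,\quad\bigotimes P_i\cong\bigotimes P'_j.
\]
We assume $X(K)\neq\emptyset$. By Kodaira vanishing, these data are parametrized by a vector bundle $A$ over $(\Pic^0)^{2m-1}$. Thus
\begin{equation}\label{dims}
\dim A=O(m^2),\qquad \dim B\sim dm^3/6,\qquad\text{where }d=h^3.
\end{equation}

Let $\PP(\cF)$ be the bundle of rank one quotients, with tautological class $\xi$. Let $S_M\subset\PP(\cF)$ be the zero scheme of $\cE\to\cF\to\cO_{\PP(\cF)}(1)$, and $f\colon S_M\to X$ the projection. Denote by $A^{\rm sm}$ the locus where $S_M$ is a smooth surface. It contains the locus $A^\circ$ where $\det M$ defines a point of $B$. The latter is nonempty by Kleiman's transversality theorem, because the determinant hypersurface is singular only in corank $\ge2$, which has codimension four. For $M\in A^\circ$, the map $f$ identifies $S_M$ with $\{\det M=0\}$, and $\xi$ with the class of the line bundle $\cL=\operatorname{coker}M$.

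Put $\lambda=\xi-\frac{m-1}2h$. For $M\in A^\circ$, Grothendieck--Riemann--Roch gives
\begin{equation}\label{grr}
f_*\lambda=\tfrac12\sum(P'_j)^2-\tfrac12\sum P_i^2+h\cdot\sum P_i
\quad\text{in }CH^2(X)\otimes\Q.
\end{equation}
A product of two homologically trivial divisors has zero Abel--Jacobi class. Hence \emph{the Abel--Jacobi class of $f_*\lambda$ vanishes modulo $hH^1$}, both $p$-adically and over $\C$.

For a surface $f\colon S\to X$ of the family over $A^{\rm sm}$ or over $B$, let $U=H_3(X,S)(-1)$ be the relative homology of $f$. Weak Lefschetz gives an exact sequence
\begin{equation}\label{ext}
0\to V\to U\to H\to0,\qquad H=\ker\bigl(f_*\colon H^2(S)(1)\to H^4(X)(2)\bigr).
\end{equation}
We use the same letters for the \'etale, de Rham and Betti realizations. Over $A^{\rm sm}$, let $H'\subset H$ be the orthogonal complement of $\xi$, and $U'\subset U$ its preimage.

\begin{lem}\label{curves}
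Suppose that $(X,\cO(1))$ is defined over a $p$-adic subfield $K_0\subset K$, and that $K$ contains all extensions of $K_0$ of degree at most $d$. Put $n=d\binom{m+1}3-1$. Then for some $M_0\in A^{\rm sm}(K)$ there are $n$ divisor classes on $S_{M_0}$ which lie in $H'$, have nondegenerate intersection matrix, and lift to $G_K$-invariant vectors of $U'$.
\end{lem}

\begin{proof}
Take all $P_i,P'_j$ trivial, and choose general sections $\ell_0,\dots,\ell_m$ of $\cO(1)$ over $K_0$. Their zero divisors have $n+1$ transversal triple points, all rational over $K$. Consider the symmetric matrix of the quadratic form $\sum_{i=0}^m\ell_iz_i^2$ on the hyperplane $\sum z_i=0$. At a point where $\ell_i=\ell_j=\ell_k=0$, its kernel is the plane of vectors supported on $\{i,j,k\}$. The forms $z_i^2,z_j^2,z_k^2$ are a basis of the quadratic forms on this plane. So the matrix meets the corank two locus of symmetric matrices transversally there. By the implicit function theorem, every nearby symmetric matrix over $K$ has corank two at $n+1$ points of $X(K)$.

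A general symmetric matrix lies in $A^{\rm sm}$. This follows from generic smoothness, since $M\mapsto M(x)v$ is surjective on symmetric matrices for all $x\in X$ and $v\ne0$. We can therefore choose such a nearby matrix $M_0$ in $A^{\rm sm}(K)$.

The fibers of $f$ over the $n+1$ points are disjoint lines $C_0,\dots,C_n$ with $\xi\cdot C_i=1$. The canonical class of $S_{M_0}$ is $mh$, so $C_i^2=-2$. Thus the classes $[C_i]-[C_0]$ lie in $H'$ and have nondegenerate intersection matrix. The map of pairs $(\operatorname{Spec}K,C_i)\to(X,S_{M_0})$ gives an invariant lift of $[C_i]$ to $U$.
\end{proof}

\section{Potentials and Monodromy of Vanishing Classes}

In this section the ground field is $\C$, and cohomology has complex coefficients.

Let $S\in B$. Contraction with $\Omega$ identifies $H^0(N_{S/X})$ with $H^0(\omega_S)$. The tangent space $T_SB$ is the kernel of $H^0(N_{S/X})\to H^1(\cO_X)$. The subspace $H^0(T_X)\cong H^0(\Omega_X^2)$ is a complement to it, because it maps isomorphically to $H^1(\cO_X)$ by hard Lefschetz. Projecting to $H$, we obtain an isomorphism
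\[
T_SB\to H^{2,0},\qquad u\mapsto\omega_u,
\]
onto the space of holomorphic forms in $H$. Dually, $H/F^0\cong T^*_SB$. Over $A^\circ$ we have $H^{2,0}\subset H'$.

For a local flat section $\nu$ of $H$, let $W_\nu$ be the integral of $\Omega$ over the $3$-chain swept out by $\nu$ as $S$ moves from a base point. Then $dW_\nu(u)=\langle\nu,\omega_u\rangle$, so the image of $\nu$ in $H/F^0$ is $dW_\nu$. For a flat section $a$ of $U$, we write $w(a)$ for its image in $U/F^0$, and $W_a$ for the potential of its image in $H$.

Shrink $A^\circ$ so that $\det\colon A^\circ\to B$ has constant rank $s$, and so that $P_i\otimes P_j^{-1}$ and $P'_i\otimes (P'_j)^{-1}$ have no $H^1$ for $i\ne j$. The second condition is automatic if $H^1(\cO_X)=0$. Otherwise a general element of $\Pic^0$ has no cohomology at all, as one sees on a Beauville--Bogomolov cover. Locally, $A^\circ$ maps onto a submanifold $\cM\subset B$ of dimension $s$. We denote its tangent bundle by $T$.

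\begin{lem}\label{MB}
The form $dW_\lambda$ vanishes at all points of $\cM$, and the kernel of the Hessian of $W_\lambda$ there is exactly $T$.
\end{lem}

\begin{proof}
The class $\lambda$ is algebraic along $\cM$. This gives the first assertion and shows that $T$ lies in the kernel.

If $u$ lies in the kernel, then $\cL$ extends to the first order deformation $S_\epsilon$ given by $u$. This extension defines a class in $\operatorname{Ext}^1_X(\cL,\cL)$. Compute this group from the resolution $\cE\to\cF$. Since $H^2(\mathcal Hom(\cF,\cE))=0$ by Kodaira vanishing, the class comes from a deformation $M_\epsilon\colon\cE_\epsilon\to\cF_\epsilon$. By our choice of $A^\circ$, both deformed bundles are sums of line bundles. Taking Fitting ideals shows that $\det M_\epsilon$ defines $S_\epsilon$. In particular $\det\cF_\epsilon\otimes\det\cE_\epsilon^{-1}\cong\cO(m)$. So $M_\epsilon$ is a tangent vector to $A$, and $u\in T$.
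\end{proof}

Let $\tilde\lambda$ be a local flat lift of $\lambda$ to $U$. By \eqref{grr}, the restriction of $w(\tilde\lambda)$ to $\cM$ is a constant in $J=V/F^0$. We normalize the lift so that this constant is zero. The derivative of $w(\tilde\lambda)$ is then a well-defined map
\[
\partial\lambda\colon TB|_{\cM}\to U/F^0
\]
which kills $T$ and lifts the Hessian of $W_\lambda$. By Lemma \ref{MB}, its cokernel $Q$ fits into an exact sequence
\begin{equation}\label{Q}
0\to J\to Q\to T^*\to0.
\end{equation}
These bundles are globally defined on $A^\circ$. Put $r=\operatorname{rank}Q=s+\dim J=O(m^2)$.

The next lemma is close to Schnell's theorem on the tube mapping \cite{Sn}.

\begin{lem}\label{mon}
The Zariski closure $G$ of the monodromy group of $U'$ on $A^\circ$ consists of all automorphisms which are the identity on $V$ and orthogonal on $H'$.
\end{lem}

\begin{proof}
Since $\pi_1(A^\circ)\to\pi_1(A^{\rm sm})$ is onto, we may use loops along which all $P_i,P'_j$ are trivial. Then $S_M$ is an intersection of $m$ very ample divisors of class $h+\xi$ in $X\times\PP^{m-1}$. Intersect $m-1$ general ones to obtain a threefold $Y$, and move the last one in a Lefschetz pencil. The vanishing cohomology is $H'$. As $H^{2,0}\neq0$, its monodromy group is Zariski dense in $O(H')$ by \cite[4.4.1, 4.4.9]{D}.

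The kernel of $G\to O(H')$ is an $O(H')$-stable subspace of $\Hom(H',V)$. It therefore equals $\Hom(H',V_1)$ for some $V_1\subset V$. The action on $U'/V_1$ factors through the reductive group $O(H')$, so $V/V_1$ is a trivial quotient representation of $U'$.

By weak Lefschetz $H_3(Y)\to H_3(X)$ is onto. Hence $U'$ is the image of $H_3(Y,S_M)$, which is spanned by Lefschetz thimbles. Each thimble is sent to its negative by its own local monodromy. So $U'$ has no nonzero trivial quotient, and $V_1=V$.
\end{proof}

We use the following theorem of Bakker and Tsimerman \cite[Theorem 1.1]{BT}. Consider a polarized integral variation of Hodge structure on a smooth variety $Z$. Let $\check D$ be the compact dual of the domain attached to its connected algebraic monodromy group, and $\Gamma\subset Z\times\check D$ the graph of the multivalued period map. Let $\Sigma\subset Z\times\check D$ be algebraic. If a component of $\Sigma\cap\Gamma$ has dimension greater than $\dim Z-\operatorname{codim}\Sigma$, then its projection lies in a proper algebraic subvariety of $Z$.

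\begin{lem}\label{hess}
At some point of $A^\circ$ there is $\nu\in H'$ such that $W_\nu|_{\cM}$ has a nondegenerate critical point there.
\end{lem}

\begin{proof}
Suppose not. Trivialize $H'$ locally, and define $W\colon\cM\to H'$ by $\langle W,\nu\rangle=W_\nu$. Since $dW(u)=\omega_u$, this is an immersion. The manifold
\[
I=\{(b,\nu)\in\cM\times H':dW_\nu|_{T_b}=0\}
\]
has the same dimension as $H'$. The kernel of the differential of $\pi\colon I\to H'$ is the kernel of the Hessian of $W_\nu|_{\cM}$, so it is everywhere nonzero. On a suitable open set, $\pi$ is thus a submersion onto a submanifold $I'$ of codimension $c\geq1$, with connected fibers of dimension $c$.

The function $\phi=\langle\nu,W(b)\rangle$ on $I$ satisfies $d\phi=\langle d\nu,W(b)\rangle$. So it descends to $I'$, and along the fiber over $\nu$ the functional $\langle\,\cdot\,,W(b)\rangle$ has constant restriction $d\phi$ to $T_\nu I'$. Hence $W$ maps each fiber onto an open part of an affine space of dimension $c$. Take the preimage of a line, and lift it to $A^\circ$. We obtain a germ of a curve $\gamma$, nonconstant in $\cM$, along which a fixed flat vector $\omega\neq0$ stays in $H^{2,0}$. Such germs pass through all points of an open set. We choose one through a Hodge generic point of $A^\circ$.

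Let $Z$ be the Zariski closure of $\gamma$. For large $m$ we have $H^0(T_X|_S)=H^0(T_X)$, so the Kodaira--Spencer map is injective on $T_SB$. By Green's infinitesimal Torelli theorem for sufficiently ample hypersurfaces \cite{G}, the period map of $H'$ is nonconstant on $Z$. The connected algebraic monodromy group on the smooth locus of $Z$ is therefore nontrivial. By Andr\'e's theorem \cite{An} it is normal in the derived generic Mumford--Tate group. The latter is $SO(H')$, by Lemma \ref{mon} and the choice of $\gamma$. Since $SO(H')$ is almost simple, the two groups are equal.

Thus $\check D$ is the variety of isotropic subspaces of $H'$ of dimension $g=\dim B$. The subspaces containing $\omega$ form a subvariety of codimension $\dim H'-1-g\ge g-1$. By \eqref{dims} this exceeds $\dim Z$. The theorem of Bakker and Tsimerman now says that $\gamma$ is not Zariski dense in $Z$, a contradiction.
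\end{proof}

Let $N$ be a vector space of local flat sections of $U'$. We call $N$ \emph{good at $b\in\cM$} if
\begin{enumerate}
\item $N\to Q_b$ is surjective, and
\item for some $a\in N$, the function $W_a|_{\cM}$ has a nondegenerate critical point at $b$.
\end{enumerate}

\begin{prop}\label{good}
Suppose that $N$ injects into $H'$, that its image is not totally isotropic, and that $\dim N\ge r+2$. Then $N$ is good on a dense open set.
\end{prop}

\begin{proof}
Take $b$ and $\nu$ as in Lemma \ref{hess}, and identify $T_b$ with an isotropic subspace of $H'$ by $u\mapsto\omega_u$. The possible $\nu$ form an open subset of $T_b^\perp$, so we may assume $\langle\nu,\nu\rangle\ne0$. We first find $g\in G$ such that $gN$ is good at $b$, using Lemma \ref{mon} three times.

First move $N$ so that its image in $H'$ contains $\nu$. This image meets $\nu^\perp$ in a subspace $N_1$ of dimension at least $s+1$. In the isotropic quadric of $\PP(\nu^\perp)$, the points orthogonal to $N_1$ have codimension at least $s$, while $\PP(T_b)$ has dimension $s-1$. By Kleiman's theorem, moving $N$ by a general element of $SO(\nu^\perp)$ makes these two sets disjoint. Then $N\to T_b^*$ is onto, and (2) still holds. The kernel of $N\to T^*_b$ has dimension at least $\dim J$ and injects into $H'$. So an element of $\Hom(H',V)$ makes this kernel map onto $J$, without changing the image in $H'$.

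The condition that $gN$ be good at $b$ is Zariski open in $g$. It therefore holds for some element of the monodromy group. In other words, $N$ is good at some point of the universal cover of $A^\circ$. On this connected manifold, (1) holds outside a proper analytic subset. In the complement, which is connected, (2) also holds outside a proper analytic subset.
\end{proof}

\begin{remark}
Choose coordinates $x$ on $\cM$ and a frame of $Q$ adapted to \eqref{Q}. Let $C(x)$ and $\overline C(x)$ be the matrices of $N\to Q$ and $N\to T^*$. The proposition says that, over the fraction field of $\C[[x]]$, the matrix $C$ has rank $r$ and the Hessian determinant is not identically zero on $\ker\overline C$. This property is unchanged by formal changes of coordinates and frames. Like Lemma \ref{MB} and the construction of $Q$, it involves only the formal solutions of the algebraic Gauss--Manin connection and the Hodge filtration. By embedding $\Kb$ in $\C$, we may use all these statements over $\Kb$.
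\end{remark}

\section{Parallel Transport over $p$-adic Fields}

We return to $K$. Near a $K$-point of a smooth base, formal flat sections converge on a small polydisc. This defines parallel transport to nearby $K$-points. The next lemma is a version, without integral models, of the variational Lefschetz theorem of Berthelot and Ogus \cite{BO}; compare also \cite{MP}.

\begin{lem}\label{lef}
To each smooth projective $S/K$ one can attach a $\Q$-subspace $\Lambda(S)\subset H^2_{\dR}(S/K)$ with the following properties.
\begin{enumerate}
\item $\Lambda(S)\cap F^1H^2_{\dR}=c_1(\Pic(S)\otimes\Q)$.
\item In a smooth projective family over a smooth base, the parallel transport of a given element of $\Lambda(S_b)$ lies in $\Lambda(S_{b'})$ for all $K$-points $b'$ close enough to $b$.
\end{enumerate}
\end{lem}

\begin{proof}
On a smooth rigid space, viewed as an adic space, put $\cG=\cO^\times/(1+p^2\cO^+)$. The pair $(\log,d\log)$ maps the complex $[1+p^2\cO^+\to\cO^\times]$, placed in degrees $0$ and $1$, to the de Rham complex. This gives a functorial map $c\colon H^1(\cG)\to H^2_{\dR}$, which on line bundles is $c_1$ up to sign. Let $\Lambda(S)$ be the $\Q$-span of its image for $S^{\rm ad}$.

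(1) The logarithm identifies $1+p^2\cO^+$ with $p^2\cO^+$, and $H^2(p^2\cO^+)[1/p]=H^2(S,\cO)$. The image of $c(\alpha)$ in this group is, up to sign, the logarithm of the coboundary of $\alpha$. If it vanishes, some $p^j\alpha$ lifts to $H^1(\cO^\times)$. That group is $\Pic(S)$ by GAGA.

(2) Let $i\colon S_b\to\mathcal S$ be the inclusion in the total space. The stalk of $\cG$ at a point $x$ is $k(x)^\times/(1+p^2k(x)^+)$, so $i^{-1}\cG_{\mathcal S}=\cG_{S_b}$. The space $S_b^{\rm ad}$ is the intersection of the preimages $\mathcal S_j$ of a shrinking sequence of closed polydiscs around $b$. These preimages are quasi-compact and quasi-separated open sets. Hence
\[
H^1(S_b^{\rm ad},\cG)=\varinjlim H^1(\mathcal S_j,\cG).
\]
So a class $\alpha$ extends to some $\mathcal S_j$. Applying $c$ gives an absolute de Rham class on $\mathcal S_j$. Its restrictions to the fibers form a flat section with values in the spaces $\Lambda(S_{b'})$.
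\end{proof}

The \'etale local system $U$ is de Rham, and its associated filtered connection is the Gauss--Manin connection on $U_{\dR}$. Indeed, Scholze's relative comparison isomorphism \cite[Theorem 8.8]{Sc} is induced by maps of complexes which are functorial in the smooth proper family. By the five lemma it applies to the cone of $f^*$, and $U$ is dual to a twisted cohomology group of this cone. The comparison respects Poincar\'e duality and Chern classes \cite[\S3]{BS}.

We also use Shimizu's theorem \cite{Sh}, in the form explained in \cite[\S3]{BS}: \emph{for a de Rham local system on a smooth base, parallel transport from a $K$-point to any sufficiently close $K$-point is induced by an isomorphism of the $(\varphi,N,G_K)$-modules $D_{\rm pst}$ of the stalks.} In particular, parallel transport preserves $D_{\cris}^{\varphi=1}$.

Let $b$ be a $K$-point of $A^{\rm sm}$ or of $B$. We call $a\in U_{\dR,b}$ \emph{admissible} if it lies in $D_{\cris}(U_b)^{\varphi=1}$ and its image in $H^2_{\dR}(S_b)$ lies in $\Lambda(S_b)$. Admissible vectors form a $\Q$-vector space. A Galois invariant lift of a divisor class is admissible and lies in $F^0$.

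\begin{prop}\label{adm}
\begin{enumerate}
\item A finite-dimensional $\Q$-space of admissible vectors stays admissible under parallel transport to all sufficiently close $K$-points.
\item If $b\in B(K)$, $a\in U_{\dR,b}$ is admissible and $w(a)\in J$, then $\exp w(a)\in\overline R$.
\end{enumerate}
\end{prop}

\begin{proof}
For (1), apply Lemma \ref{lef}(2) and Shimizu's theorem to a basis.

In (2), the image of $a$ in $H/F^0$ is zero. By Lemma \ref{lef}(1), the image of $a$ in $H_{\dR}$ is then the class of some $L\in\Pic(S_b)\otimes\Q$. The cycle $z=f_*c_1(L)$ is homologically trivial. Let $y\in U_b$ lift the \'etale class of $L$. The image of $AJ(z)$ in $H^1(K,V)$ is represented, up to sign, by the cocycle $\sigma\mapsto(\sigma-1)y$; see \cite[Lemma 9.4]{Ja}.

Now $a-y$ lies in $\mathbf B_{\cris}^{\varphi=1}\otimes V$ and maps to $w(a)$ in $(\mathbf B_{\dR}/\mathbf B_{\dR}^+)\otimes V$. Therefore $\exp w(a)$ is represented by $(\sigma-1)(a-y)=-(\sigma-1)y$.
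\end{proof}

\section{The Local Bloch--Kato Conjecture for Threefolds with Trivial Canonical Bundle}

\begin{thm}\label{main}
Let $K$ be a finite extension of $\Q_p$, and $X/K$ a smooth projective geometrically connected threefold with trivial canonical bundle. Then
\[
H^1_e(K,V_X)\subset R(X)\subset H^1_g(K,V_X).
\]
\end{thm}

A $p$-adic field has only finitely many extensions of bounded degree. By Lemma \ref{reduce} we may thus enlarge $K$, \emph{independently of $m$}, so that $X(K)\ne\emptyset$ and Lemma \ref{curves} applies. Put $e=[K:\Q_p]$. Since $r=O(m^2)$, we can fix a large $m$ with
\begin{equation}\label{ineq}
n>2er+4.
\end{equation}

Transport the $n$ invariant vectors of Lemma \ref{curves} from $M_0$ to a nearby point of $A^\circ(K)$, with image $b_1\in B(K)$. Extend them to flat sections of $U$ near $b_1$ in $B$, and let $N$ be their $\Q$-span. By Proposition \ref{adm}(1), applied first on $A^{\rm sm}$ and then on $B$, the space $N$ is admissible at all $K$-points near $b_1$.

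From now on $\cM$ is the $K$-analytic image of a small neighborhood of the chosen point of $A^\circ(K)$. Along $\cM$, the sections in $N$ lie in $U'$. Their intersection form is nondegenerate.

\begin{lem}\label{point}
There are points $b\in\cM$ arbitrarily close to $b_1$ with the following properties. The $\Q_p$-linear map $N\otimes\Q_p\to Q_b$ is surjective, and $W_a|_{\cM}$ has a nondegenerate critical point at $b$ for some $a\in N\otimes\Q_p$.
\end{lem}

\begin{proof}
Let $x\in K^s$ be coordinates on $\cM$ centered at $b_1$. Using a $\Q$-basis of $N$, form the matrices $C(x)$, $\overline C(x)$ and the Hessians as in the remark in Section 4. Their entries are convergent power series over $K$. Let $\sigma_1,\dots,\sigma_e$ be the $\Q_p$-embeddings of $K$ in $\Kb$, with $\sigma_e$ the inclusion. We write a superscript $\sigma_j$ for the action on coefficients.

By \eqref{ineq}, a subspace of $N\otimes\Kb$ of codimension at most $(e-1)r$ has dimension greater than both $n/2$ and $r+2$. In particular it is not totally isotropic. By Proposition \ref{good} and the remark after it, such a subspace is good at some points of $\Kb^s$ arbitrarily close to $0$. The same holds for the series conjugated by $\sigma_j$, as we see by extending $\sigma_j$ to an automorphism of $\Kb$.

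Start with $N_0=N\otimes\Kb$. For $j=1,\dots,e$, choose a small $x_j\in\Kb^s$ at which $N_{j-1}$ is good for the series conjugated by $\sigma_j$, and set $N_j=N_{j-1}\cap\ker C^{\sigma_j}(x_j)$. The tuple $(x_1,\dots,x_e)$ has two properties:
\begin{itemize}
\item the matrix obtained by stacking the $C^{\sigma_j}(x_j)$ has rank $er$;
\item some vector of $\bigcap_j\ker\overline C^{\sigma_j}(x_j)$ has nondegenerate Hessian at $x_e$.
\end{itemize}
Express such a kernel vector by Cramer's rule, and multiply its Hessian determinant by a maximal minor of the stacked matrix. We obtain a nonzero convergent series $\Theta(x_1,\dots,x_e)$ whose nonvanishing implies both properties.

The map $x\mapsto(\sigma_jx)_j$ induces an isomorphism $K^s\otimes_{\Q_p}\Kb\cong(\Kb^s)^e$. Hence $\Theta(\sigma_1x,\dots,\sigma_ex)$ is a nonzero convergent series in the $\Q_p$-coordinates of $x$. So it is nonzero at arbitrarily small $x\in K^s$.

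At the corresponding point $b$, the stacked matrix is the matrix of $N\otimes\Q_p\to Q_b$ after extension of scalars from $\Q_p$ to $\Kb$. This map is therefore surjective. Likewise the Hessian determinant is a nonzero polynomial on $\ker(N\otimes\Q_p\to T_b^*)\otimes_{\Q_p}\Kb$, so it is nonzero at some $\Q_p$-point.
\end{proof}

Fix such a point $b$, and put $N_b=\ker(N\otimes\Q_p\to T_b^*)$. By \eqref{Q} we obtain a surjection $\rho\colon N_b\to J$.

\begin{prop}\label{limit}
If $a_0\in N_b$ and $W_{a_0}|_{\cM}$ has nondegenerate Hessian at $b$, then $\exp\rho(a_0)\in\overline R$.
\end{prop}

\begin{proof}
By \eqref{grr}, the class $\lambda$ on $S_b$ has a Galois invariant lift $\tilde\lambda\in U_b$. Extend it to a flat section on $B$ near $b$. It is admissible at nearby $K$-points. The section $w(\tilde\lambda)$ is zero at $b$ and constant along $\cM$, so it vanishes on $\cM$.

Choose coordinates $(x,y)$ on $B$ centered at $b$, with $\cM=\{y=0\}$. Trivialize $U/F^0$ compatibly with the constant subbundle $J$ and with the frame $dx,dy$ of the quotient $T^*B$. For $t\in K$ and $a\in N\otimes K$, set
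\[
\Phi(t,a,x,y)=t^{-1}w(\tilde\lambda)(x,ty)+w(a)(x,ty).
\]
Since $w(\tilde\lambda)(x,0)=0$, this extends analytically across $t=0$, with
\[
\Phi(0,a,x,y)=\partial\lambda_x(y)+w(a)(x,0).
\]
Let $\overline\Phi$ be the projection of $\Phi$ to $T^*B$. Its components at $t=0$ are
\[
\overline\Phi(0,a,x,y)=\bigl(\partial_xW_a(x,0),\ \partial_y^2W_\lambda(x,0)\,y+\partial_yW_a(x,0)\bigr).
\]
The matrix $\partial_y^2W_\lambda(0,0)$ is invertible by Lemma \ref{MB}. So there is a unique $y_0$ with $\overline\Phi(0,a_0,0,y_0)=0$. At this point $\Phi$ lies in $J$ and is congruent to $w(a_0)$ modulo the image of $\partial\lambda$. Hence it equals $\rho(a_0)$. The Jacobian of $\overline\Phi$ with respect to $(x,y)$ there is block triangular, with invertible diagonal blocks $\partial_x^2W_{a_0}$ and $\partial_y^2W_\lambda$.

By the implicit function theorem, $\overline\Phi=0$ has a $K$-analytic solution $(x,y)$, depending on $(t,a)$ near $(0,a_0)$. Now take $t\in\Q^\times$ and $a\in N$ tending $p$-adically to $0$ and $a_0$. The points $b'=(x,ty)\in B(K)$ tend to $b$. At $b'$ the vector $t^{-1}\tilde\lambda+a$ is admissible, being a rational combination of admissible vectors. Its image under $w$ is $\Phi\in J$. So $\exp\Phi\in\overline R$ by Proposition \ref{adm}(2). Finally $\Phi\to\rho(a_0)$, and $\overline R$ is closed because it is a subspace of a finite-dimensional $\Q_p$-vector space.
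\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{point}, the vectors $a_0$ allowed in Proposition \ref{limit} form a nonempty Zariski open subset of $N_b$. They therefore span $N_b$. Since $\rho$ is onto, $\exp(J)\subset\overline R$, and Lemma \ref{reduce} gives the first inclusion. The second was recalled in Section 2.
\end{proof}

\begin{cor}\label{equal}
In Theorem \ref{main}, we have $R(X)=H^1_g(K,V_X)$ if and only if $D_{\cris}(V_X)^{\varphi=1}=0$. This holds if $X$ has potentially good reduction, or is an abelian threefold, or is a complete intersection in projective space. In these cases
\[
\dim_{\Q_p}R(X)=[K:\Q_p]\,(1+h^{2,1}(X)).
\]
\end{cor}

\begin{proof}
Sufficiency follows from \eqref{ge}. Conversely, the Tate pairing of $AJ(z)$ and $AJ(z')$ is the class of $z\cdot z'\in CH^4(X)=0$. So $R(X)$ is isotropic. If $R(X)=H^1_g$, then $H^1_g\subset(H^1_g)^\perp=H^1_e$, and \eqref{ge} gives the vanishing.

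If $H^3$ satisfies the $p$-adic weight-monodromy conjecture, then Frobenius has weights at most $-1$ on $D_{\cris}(V_X)$, and hence no fixed vector. This is known for potentially good reduction \cite{KM}, for abelian varieties \cite{CI}, and for complete intersections \cite{BKV}. In these cases $\exp$ is injective, which gives the dimension.
\end{proof}

\begin{remark}
We do not prove that $D_{\cris}(V_X)^{\varphi=1}$ vanishes for every Calabi--Yau threefold with bad reduction. The corollary shows that this consequence of the weight-monodromy conjecture is the only thing missing for equality with $H^1_g$.
\end{remark}

\section{Application: Cycles Defined over Number Fields}

The surfaces produced in Proposition \ref{limit} are isolated points of Noether--Lefschetz loci. This allows us to descend the cycles.

\begin{cor}
In Theorem \ref{main}, suppose that $X=X_0\otimes_kK$ for a number field $k\subset K$. Then there is a number field $k'$ with $k\subset k'\subset K$ such that the span of the Abel--Jacobi classes of homologically trivial one-cycles on $X_0\otimes_kk'$ contains $H^1_e(K,V_X)$.
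\end{cor}

\begin{proof}
Let $K^a$ be the algebraic closure of $k$ in $K$. It is henselian and dense in $K$, and its absolute Galois group is $G_K$. Since $H^1_e$ has finite dimension, it suffices to find the cycles over $K^a$. The reductions of Lemma \ref{reduce} remain valid, because finite extensions of $K$ descend to $K^a$ and $\Pic^0(K^a)$ is dense in $\Pic^0(K)$. We take $\cO(1)$ defined over $k$.

Consider a point $b'$ from the proof of Proposition \ref{limit}. Let $L$ be a line bundle on $S_{b'}$ whose class $\nu$ is a nonzero multiple of the image of $t^{-1}\tilde\lambda+a$. The Jacobian of $\overline\Phi$ is invertible, so $b'$ is a nondegenerate critical point of $W_\nu$ on $B$. Hence $L$ extends along no nonzero tangent vector of $B$ at $b'$. If $b'$ were not algebraic over $k$, a $k$-derivation of $K$ moving its coordinates would give such an extension. Therefore $S_{b'}$ is defined over $K^a$.

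The N\'eron--Severi class of $L$ is Galois invariant. So a multiple of it is represented by a line bundle over $K^a$. By the proof of Proposition \ref{adm}, the Abel--Jacobi class in $H^1(K,V)$ depends only on the N\'eron--Severi class. Thus all the classes used in Proposition \ref{limit} come from cycles over $K^a$.
\end{proof}

\end{document}
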